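\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\oo}{\mathcal O}
\newcommand{\LL}{\Lambda}
\newcommand{\GG}{\mathfrak G}
\newcommand{\MM}{\mathcal M}
\newcommand{\bA}{\mathbf A}
\newcommand{\NN}{\mathbf N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\chr}{char}
\numberwithin{equation}{section}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
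\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}

\begin{document}
\title[Main conjectures at every ordinary prime]{Main conjectures for number fields containing a CM field, unconditionally and at every ordinary prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a CM field with a $p$-ordinary CM type. We prove the equivariant main conjecture for the $p$-adic $L$-functions of Katz and Kings--Sprang over every finite extension of $F$. The proof uses no unproved conjecture. It covers every branch character and every ordinary prime, including $p=2$ and ramified primes. We deduce a Yager-type theorem for Rubin--Stark elements that assumes only their existence, an exceptional zero formula in every order, and a theorem on CM abelian varieties.
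\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The main conjecture for CM fields \cite[p.~90]{HT94} predicts that Katz's $p$-adic $L$-function generates the characteristic ideal of an Iwasawa module ramified at half of the primes above $p$. For imaginary quadratic fields it is due to Rubin \cite{Ru91}; see also \cite{JK}. In higher degree, its anticyclotomic part is studied in \cite{HT93,HT94,Hi06,Lee}. In all variables there is Hsieh's theorem \cite{Hs}, completed in \cite{BHTY}: the $p$-adic $L$-function divides the characteristic ideal. It requires $p$ to be prime to $6$, to the discriminant, to the relative class number and to the order of the branch character $\chi$, and it restricts the ramification of $\chi$ at $p$. It gives equality only for special $\chi$.

B\"uy\"ukboduk \cite[Theorem A]{Bu} expressed the characteristic ideal through Rubin--Stark elements, which reduces the main conjecture to an analogue of Yager's theorem \cite{Ya}. He assumed the Rubin--Stark and $\Sigma$-Leopoldt conjectures, and excluded certain $\chi$.

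Here we prove the main conjecture itself. In outline:
\begin{enumerate}
\item[1.] Theorem A is the equivariant main conjecture, with none of the above hypotheses. The base field need only contain a CM field, which is the generality in which Kings and Sprang \cite{KS} constructed the $p$-adic $L$-function.
\item[2.] Theorem B gives the conclusions of Theorems A and B of \cite{Bu} from the Rubin--Stark conjecture alone.
\item[3.] Theorems C and D are unconditional applications to exceptional zeros and to CM abelian varieties.
\end{enumerate}

We now fix the setting. Let $F$ be a CM field with maximal real subfield $K$ and complex conjugation $c$. Let $p$ be any prime, and fix an isomorphism $\CC\cong\CC_p$. Let $\Sigma$ be a CM type of $F$. Our only hypothesis is that $\Sigma$ is \emph{$p$-ordinary}: the sets $\Sigma_p$ and $\Sigma_p^c$ of $p$-adic primes induced by $\Sigma$ and $\Sigma^c$ are disjoint.

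Let $L$ be any finite extension of $F$, and put $2g=[L:\QQ]$. We also write $\Sigma$, $\Sigma_p$, $\Sigma_p^c$ for the corresponding sets of embeddings and primes of $L$. Put $\Nm=\prod_{\sigma\in\Sigma}\sigma$. A Hecke character $\chi$ has \emph{type} $(\alpha,\beta)$ if $\chi_\infty(z)=\Nm(z)^\alpha\overline{\Nm(z)}{}^{-\beta}$. Fix an everywhere unramified character of $F$ of some type $(k_0,0)$, $k_0>0$, whose $p$-adic avatar $\xi$ has values in $1+2p\ZZ_p$.

\begin{define}
An abelian extension $L_\infty/L$, or its Galois group $G$, is \emph{admissible} if $G$ is the product of some $\ZZ_p^s$ and a finite group, and both $\xi$ and the cyclotomic character $\cyc$ factor through $G$.
\end{define}

Every abelian $p$-adic Lie extension lies in an admissible one. Let $S$ be a finite set of finite primes, disjoint from $\Sigma_p$, that contains all other primes ramified in $L_\infty$. Put $W=W(\overline{\mathbb F}_p)$. The $p$-adic $L$-function $\zeta_S\in W[[G]]$ satisfies
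\begin{equation}\label{eq:int}
\zeta_S(x)=C_L\,\Omega_1^{\alpha}\Omega_2^{\beta}\,(\alpha-1)!^{\,g}\prod_{\fp\in\Sigma_p}\gamma(0,\chi_\fp)^{-1}\cdot L^{S\cup\Sigma_p}(0,\chi)
\end{equation}
when $x$ is the avatar of a character $\chi$ of type $(\alpha,\beta)$ with $\alpha\ge1$ and $\beta\ge0$. Here the $\Omega_i\in\CC_p^\times$ are ratios of $p$-adic and complex periods. The factor $\gamma$ is Tate's, for the additive character $\mathbf e\circ\mathrm{Tr}$ and the self-dual measure, where $\mathbf e:\QQ_p/\ZZ_p\cong\mu_{p^\infty}$. We normalize $\zeta_S$ by requiring that $C_L$ be a $p$-adic unit. If $L=F$ and $p$ is odd and unramified, this is the usual normalization up to a unit.

Let $\mathfrak X_S$ be the Pontryagin dual of the extended Selmer group of $\ZZ_p[[G]]^\vee$ that is unrestricted at $\Sigma_p$, trivialized at $S$ and unramified elsewhere (see \S\ref{ss:sel}).

\begin{thma}
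For every $L\supset F$, every admissible $G$ and every $S$ as above,
\[\Fitt_{\ZZ_p[[G]]}(\mathfrak X_S)\cdot W[[G]]=\zeta_S\cdot W[[G]].\]
\end{thma}

Here is the classical form. Let $\chi:G_L\to\oo^\times$ have finite order prime to $p$, where $\oo=\ZZ_p[\chi]$, and let $L_\chi$ be the field it cuts out. Let $\tilde L$ be the compositum of the $\ZZ_p$-extensions of $L$, and put $\Gamma=\Gal(\tilde L/L)$ and $\LL=\oo[[\Gamma]]$. Let $X^\chi$ be the $\chi$-part of the Galois group of the maximal abelian pro-$p$ extension of $L_\chi\tilde L$ unramified outside $\Sigma_p$. Let $\mathcal L^\Sigma_\chi$ be the $\chi$-branch of $\zeta_S$ for the smallest possible $S$. Theorem A gives
\begin{equation}\label{eq:classical}
\chr(X^\chi)\,W[[\Gamma]]=(\mathcal L_\chi^\Sigma).
\end{equation}
For $L=F$ this is Conjecture 1 of \cite{Bu}.

Let $\mathfrak U^\chi$ be the $\chi$-part of the inverse limit of the semi-local units above $\Sigma_p$ along $L_\chi\tilde L$. Let $\varepsilon^\chi$ be the tower of Rubin--Stark elements.

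\begin{thmb}
Assume \cite[Conjecture B$'$]{Ru96} for the finite abelian extensions of $L$. Then
\[\chr\bigl((\wedge^g\mathfrak U^\chi)^{**}/\LL\cdot\mathrm{loc}(\varepsilon^\chi)\bigr)=\chr(X^\chi),\]
and $\mathcal L^\Sigma_\chi$ generates this ideal in $W[[\Gamma]]$.
\end{thmb}

Here $**$ is the reflexive hull, which is unnecessary when $\mathfrak U^\chi$ is free, as it is in \cite{Bu}.

Next let $\chi\ne1$ be any character of $G$ of finite order. Let $J\subset S$ be the set of primes that split completely in $L_\chi$, and enlarge $S$ if necessary so that $J\ne S$. For $v\in J$, fix a prime of $L_\chi$ above $v$ and let $\rho_v:L_v^\times\to\ZZ_p$ be a continuous homomorphism. Localization at $\Sigma_p$ and the $\rho_v$ define a map between spaces of dimension $g+|J|$,
\[(\oo_{L_\chi,J}^\times\otimes\overline\QQ_p)^\chi\longrightarrow\Bigl(\prod_{\mathfrak P\mid\Sigma_p}\oo^\times_{L_\chi,\mathfrak P}\,\widehat\otimes\,\overline\QQ_p\Bigr)^\chi\oplus\overline\QQ_p^{\,J}.\]
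Let $R_\chi(\rho)$ be its determinant in fixed bases.

\begin{thmc}
There is a constant $u\neq0$ such that $\zeta_{S\setminus J}(\chi)=uR_\chi(\ord)$ and, for every continuous homomorphism $\rho:G\to\ZZ_p$,
\[\zeta_S\bigl(\chi(1+Y)^\rho\bigr)\equiv uR_\chi(\rho)(-Y)^{|J|}\pmod{Y^{|J|+1}}.\]
\end{thmc}

The function $\zeta_{S\setminus J}$, which keeps the Euler factors at $J$, is constructed in \S\ref{s:eis}. Earlier work on these zeros includes \cite{BS} and \cite{BH}.

\begin{thmd}
Let $A$ be an abelian variety over a number field $L$, with complex multiplication defined over $L$ and potentially ordinary reduction at the primes above $p$. Then $L(A/L,1)\ne0$ if and only if $A(L)$ and the $p$-primary part of the Tate--Shafarevich group are both finite.
\end{thmd}

The proof of Theorem A has three steps.

First we prove a refined class number formula, in the spirit of Gross \cite{Gr} and Colmez \cite{Co}. It computes the tame derivatives of $\zeta_S$ at the trivial character of every $L$. We use the simplest case of the Kings--Sprang class and the local cocycles of Spie\ss\ and Dasgupta--Spie\ss\ \cite{DS}.

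Next we factor both sides of this formula over a cyclic extension and compare irreducible factors. This idea is due to Tan \cite{Tan} over function fields. Here it proves Theorem A up to a substitution $x\mapsto x^b$ on characters, for an unknown $b\in\widehat\ZZ^\times$.

Finally we show that $b=1$. Since $b$ does not depend on the character, it can be tested on one convenient family over $F$. There we use the CM congruences of Hida and Tilouine, in a weak form that we prove for all $p$.

We do not prove the Rubin--Stark conjecture. Also, Theorem B is an equality of ideals, as conjectured in \cite{Bu}; we do not obtain an equality of elements like Yager's.

\subsection{Notation}
The reciprocity map sends uniformizers to geometric Frobenius elements, and $x(v)$ is the value of a character $x$ on a uniformizer at $v$. Put $x^*=x^{-1}\cyc$. For $a\in\widehat\ZZ^\times$, let $[a]$ be the automorphism of a completed group ring with $([a]f)(x)=f(x^a)$. We write $\doteq$ for equality up to a unit, and $\propto$ for equality up to a non-zero constant. The letter $\oo$ denotes the ring of integers of a sufficiently large finite extension of $\QQ_p$.

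Put $\oo_\Sigma=\prod_{\fp\in\Sigma_p}\oo_{L_\fp}$, $L_\Sigma=\oo_\Sigma[1/p]$ and $U_1=1+p^3\oo_\Sigma$.

From now on $S$ is any \emph{non-empty} finite set of finite primes disjoint from $\Sigma_p$. Let $\mathcal G_S$ be the Galois group of the maximal abelian extension of $L$ unramified outside $S\cup\Sigma_p$. If $\chi$ is a character of an extension $L'$ of $L$, let $S[\chi]$ be the set of primes of $L'$ outside $\Sigma_p$ that lie above $S$ or ramify in $\chi$.

For $v\notin\Sigma_p$ the number $\xi(v)$ has infinite order, since its complex absolute value is not $1$. The same holds for $\xi^c(v)$ if $v\notin\Sigma_p^c$. So in an admissible group every decomposition group of a finite prime is infinite, and those above $p$ have rank at least two.

\section{Selmer complexes and Selmer groups}

\subsection{Selmer complexes}\label{ss:sel}
Let $R$ be a complete noetherian semi-local $\ZZ_p$-algebra with finite residue fields, and let $x:\mathcal G_S\to R^\times$ be a character. Let $C_S(x)$ be the Selmer complex \cite{Ne} of $R(x)$ with no condition at $\Sigma_p$, the zero condition at $S$, and the unramified condition at all other primes. It is perfect and commutes with base change.

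With any coefficients, $H^0$ vanishes because $S\neq\emptyset$, and $H^3$ vanishes by duality because $\Sigma_p\ne\emptyset$. The Euler characteristic is $-g+\sum_{v\in\Sigma_p^c}[L_v:\QQ_p]=0$. Hence
\[C_S(x)\cong[R^h\xrightarrow{\,M\,}R^h]\quad\text{in degrees }1,2.\]
Put $\tau_S(x)=\det M$. For the tautological character of an admissible $G$ we write $C_S$ and $\tau_S$. Then $\mathfrak X_S=H^1(C_S\otimes\ZZ_p[[G]]^\vee)^\vee$ is the cokernel of the transpose of $M$, so $\Fitt(\mathfrak X_S)=(\tau_S)$.

We use Poitou--Tate duality in the following form. For a finite $R$-module $N$, the group $\Hom_R(H^2(C_S(x)),N)$ is $H^1$ of the dual Selmer complex of $N(x^*)$. That complex has the zero condition at $\Sigma_p$ and no condition at $S$.

\begin{lemma}\label{l:artintau}
Let $x$ be the tautological character of an admissible $G$. Let $V$ be an $\oo$-lattice in an Artin representation unramified outside $S\cup\Sigma_p$. Then the ideal $(\tau_S(V\otimes x))$ depends only on $V\otimes\QQ$. It is multiplicative in $V$ and invariant under induction.
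\end{lemma}
\begin{proof}
Suppose $\varpi V'\subset V\subset V'$, where $\varpi$ is a uniformizer. The Selmer complex of $(V'/V)\otimes x$ is perfect over $(\oo/\varpi)[[G]]$ with Euler characteristic zero. Its determinant over $\oo[[G]]$ is therefore the unit ideal. The rest is Shapiro's lemma.
\end{proof}

Let $Q$ be a set of $r$ primes outside $S\cup\Sigma_p$ on whose decomposition groups $x$ is trivial. Let $C^Q$ be the complex obtained from $C_S(x)$ by taking $H^0(L_v,R)$ as the local condition at each $v\in Q$. Evaluation at Frobenius elements gives a triangle $C^Q\to C_S(x)\to R^Q[-1]$. Thus $C^Q=[R^h\to R^h\oplus R^Q]$, with matrix $\binom MB$ for some $B$.

There are boundary maps $\partial:\Hom(L_v^\times,R)=H^1(L_v,R)\to H^2(C^Q)$. We choose signs so that $\partial(\ord_v)$ is the class of the basis vector indexed by $v$.

\begin{define}
For $\rho=(\rho_v)_{v\in Q}$, let $M(\rho)$ be the square matrix obtained from $\binom MB$ by adjoining lifts of the $\partial\rho_v$ as columns. Put $T_S^Q(x;\rho)=\det M(\rho)$.
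\end{define}

This is a multilinear form in the $\rho_v$, and
\begin{equation}\label{eq:T}
T_S^\emptyset=\tau_S,\qquad T_S^{Q\cup v}(x;\rho,\ord_v)=T_S^Q(x;\rho),\qquad T^Q_{S\cup v}(x)\doteq(1-x(v))T_S^Q(x).
\end{equation}
The last relation holds for $v\notin S\cup Q\cup\Sigma_p$, and comes from the triangle that compares the zero and unramified conditions at $v$. Its unit is independent of $Q$. So is the unit produced by changing the presentation $M$.

Let $\rho^{(j)}$ be finitely many homomorphisms from $\mathcal G_{S\cup Q}$ to $\ZZ_p$. If $p$ is nilpotent in $R$, we also allow values in $\ZZ/p^k$ for large $k$. Put
\begin{equation}\label{eq:Psi}
\Psi=\prod_j(1+Y_j)^{\rho^{(j)}},\qquad\rho=\sum_jY_j\rho^{(j)}.
\end{equation}

\begin{lemma}\label{l:bock}
We have $\tau_{S\cup Q}(x\Psi)\doteq T_S^Q(x;\rho)$ modulo $(Y)^{r+1}$. The unit depends only on the presentations at $Y=0$.
\end{lemma}
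\begin{proof}
The triangle $C_{S\cup Q}(x)\to C^Q\to R^Q$ presents $C_{S\cup Q}(x)$ by $\binom MB$ followed by $r$ zero columns. These columns correspond to the classes $1\in H^0(L_v,R)$. Lift this presentation to $x\Psi$. The linear term of the column indexed by $v$ represents the Bockstein of its class. That is $\pm\partial\rho_v$, because the local Bockstein map is cup product with $\rho_v$.
\end{proof}

\subsection{Auxiliary primes}
We pass to limits over sequences of primes, as in \cite{Sw}. Fix a non-principal ultrafilter on $\mathbb N$. Limits over $n$ and the words ``almost all $n$'' refer to it. Fix an admissible $G$, and let $\GG$ be the group of sequences in $G_L$ whose image in $G$ tends to $1$.

An \emph{ultraprime} for $G$ is a sequence $\ell=(\ell_n)$ of primes of degree one, with a sequence $\varphi_\ell\in\GG$ of Frobenius elements. Sequences that agree for almost all $n$ are identified. For each $k$ and almost all $n$, the module $\Hom(L_{\ell_n}^\times,\ZZ/p^k)$ has a basis $\ord,\log$. We fix a generator of $\ZZ_p(1)$, and choose $\log$, compatibly in $k$, so that its Tate pairing with an unramified class $s^*$ is $s^*(\varphi_\ell)$.

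Let $Q$ be a finite set of ultraprimes, and let $x:G\to R^\times$ be unramified outside $S\cup\Sigma_p$. Let $\rho_\ell\in R\ord\oplus R\log$. Over each finite quotient of $R$, the matrix $M(\rho)$ is defined for almost all $n$. We make the choices compatibly and take limits. This gives $M(\rho)$ and $T_S^Q(x;\rho)$ over $R$, and \eqref{eq:T} still holds.

\begin{lemma}\label{l:GW}
Let $G'\twoheadrightarrow G$ be admissible. There is a power $e$ of $p$ with the following property. Let $\rho_\ell\in\ZZ_p\ord\oplus\ZZ_p\log$ for $\ell\in Q$, and let $\gamma\in G'$ satisfy $\cyc(\gamma)=1$. Then there are primes $q_n$ of degree one with Frobenius tending to $\gamma^e$, and homomorphisms $G_L\to\ZZ/p^{k_n}$ with $k_n\to\infty$, that are unramified outside $Q\cup q$ and have component $eh_L\rho_\ell$ at each $\ell$. On the units at $q_n$ they are $h_L$ times a surjection. Here $h_L$ is the class number.
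\end{lemma}
\begin{proof}
Let $U_n$ be the group of $Q_n$-units, and take $k=k_n$ growing slowly. The group $H^1(G',\mu_{p^k})$ is killed by $\cyc(\sigma)-1$ for every $\sigma\in G'$, hence by a fixed $e$. By Kummer theory, the kernel of $G_L\to G'$ maps onto a subgroup of $\Hom(U_n,\ZZ/p^k)$ containing all multiples of $e$. The elements above $\gamma^e$ therefore also realize all multiples of $e$.

By Chebotarev's theorem, choose $q_n$ so that its power residue symbol on $U_n$ is $-e\sum\rho_\ell$. This symbol and the $e\rho_\ell$ define a homomorphism on a subgroup of the id\`ele class group of index dividing $h_L$. Compose it with the $h_L$-th power map.
\end{proof}

Now let $R$ be a domain with fraction field $\kappa$, and assume that every $\rho_\ell\ne0$. Reduce a vector in the kernel of $M(\rho)$ modulo an open ideal. For almost all $n$, it gives a Selmer class whose localization at each $\ell$ is a multiple of $\rho_\ell$. In the limit we obtain a homomorphism $s:\GG\to\kappa$. It has \emph{eigencharacter} $x$, meaning that $s(\sigma\varphi\sigma^{-1})=x(\sigma)s(\varphi)$. By duality, a vector in the left kernel gives $s^*:\GG\to\kappa$ with eigencharacter $x^*$.

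\begin{define}
The pair $(x,S)$ is \emph{regular} if $x|_{G_v}\ne1$ for all $v\in S$ and $x^*|_{G_\fp}\ne1$ for all $\fp\in\Sigma_p$. If $G$ has rank two, we also call $(1,\{v_0\})$ regular.
\end{define}

\begin{lemma}\label{l:inj}
If $(x,S)$ is regular, both kernels of $M(\rho)$ inject into $\Hom(\GG,\kappa)$.
\end{lemma}
\begin{proof}
Suppose $s=0$ and $x(\sigma)\neq1$. Every cocycle satisfies
\[s([\sigma,\varphi])=(x(\sigma)-1)s(\varphi)-(x(\varphi)-1)s(\sigma),\]
and sequences of commutators lie in $\GG$. So $x(\sigma)-1$ kills the cohomology class, modulo each open ideal and for almost all $n$. Hence the coordinates of our vector indexed by $Q$ vanish, and $x(\sigma)-1$ times the vector comes from $\bigoplus_{v\in S}H^0(L_v,\cdot)$. A fixed non-zero element of $R$ kills these groups, so the vector is zero. The same argument applies to $s^*$, with $\Sigma_p$ in place of $S$.

It remains to treat $s$ for $x=1$. If $s=0$, the classes converge to a homomorphism on $G$ that is unramified at $\Sigma_p^c$. It is a multiple of $\log\xi$, and it vanishes at $v_0$, so it is zero. Since $|S|=1$, the group $H^0(L_{v_0},\cdot)$ contributes nothing.
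\end{proof}

We will choose new ultraprimes by the following principle. Given finitely many homomorphisms as above and $\varphi\in\GG$, Chebotarev's theorem gives a new ultraprime whose Frobenius has the same values as $\varphi$. Eigenspaces for distinct eigencharacters are linearly independent. In characteristic zero, a non-zero polynomial in linearly independent homomorphisms cannot vanish on a coset of a subgroup of finite index in $\GG$, because the image of such a coset is Zariski dense.

\begin{lemma}\label{l:exp}
Fix $x$, $S$, $Q$ and $\rho$. For new ultraprimes $\lambda_1,\dots,\lambda_m$ put
\[T(t)=T_S^{Q\cup\{\lambda_i\}}\bigl(x;\rho,(\ord+t_i\log)_i\bigr).\]
\begin{enumerate}
\item[(i)] Let $s_1,\dots,s_d$ and $s_1^*,\dots,s_d^*$ come from bases of the two kernels of $M(\rho)$. There is $C\ne0$, independent of the $\lambda_i$, such that
\[T(t)=C\det\Bigl(\sum_it_i\,s_j(\varphi_{\lambda_i})s_k^*(\varphi_{\lambda_i})\Bigr)_{j,k}+(\text{terms of degree}>d).\]
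\item[(ii)] Suppose $T_S^Q(x;\rho)\ne0$. The coefficient of $t_1t_2$ in $\log(T(t)/T(0))$ is $s(\varphi_{\lambda_2})s^*(\varphi_{\lambda_2})$, where $s$ and $s^*$ depend only on $\lambda_1$ and have eigencharacters $x$ and $x^*$. The class $s$ is ramified at $\lambda_1$ and at no other new ultraprime. If $(x,S)$ is regular, then $s^*\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
With $t=\mathrm{diag}(t_i)$, the enlarged matrix has the form
\[\begin{pmatrix}M(\rho)&B^*t\\ B'&1+Dt\end{pmatrix}.\]
The $i$-th row of $B'$ sends a kernel vector to $s(\varphi_{\lambda_i})$. By duality, a left kernel vector sends the $i$-th column of $B^*$ to $\pm s^*(\varphi_{\lambda_i})$. Taking the Schur complement gives (i).

For (ii), write $T(t_1,t_2)/T(0)=1+a_1t_1+a_2t_2+a_{12}t_1t_2$. The matrix for $(\rho,\log-a_1\ord)$ on $Q\cup\lambda_1$ has corank one. Its kernel vector has a non-zero last coordinate, since $M(\rho)$ is invertible. Adding $\lambda_2$ gives the determinant $T(0)(a_{12}-a_1a_2)t_2$. Now apply (i), and absorb the constant into $s^*$.
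\end{proof}

\begin{prop}\label{p:generic}
Consider finitely many regular pairs $(x,S)$.
\begin{enumerate}
\item[(i)] Any $Q$ can be enlarged so that all the forms $T_S^Q(x)$ are non-zero.
\item[(ii)] If the $x$ are distinct characters of finite order with values in $\overline\QQ_p$, then $Q$ can be enlarged so that these forms are absolutely irreducible and pairwise non-proportional.
\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{eq:T}, non-vanishing and non-proportionality persist when $Q$ grows.

(i) Choose $\varphi_1,\dots,\varphi_d$ successively so that both $(s_j(\varphi_i))$ and $(s_k^*(\varphi_i))$ are invertible. This is possible by Lemma \ref{l:inj}, since a group is not the union of two proper subgroups. Then apply Lemma \ref{l:exp}(i).

(ii) Choose $\rho$ at which no form vanishes, and add any $\lambda_1$. The functions $ss^*$ of Lemma \ref{l:exp}(ii) for two different characters are different polynomials, as one sees from the eigencharacters. A suitable $\lambda_2$ therefore makes the forms non-proportional.

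A non-zero multilinear form is square-free. So each irreducible factor of each form has a zero $\rho$, with all $\rho_\ell\ne0$, at which the gradient of the form is non-zero. There $M(\rho)$ has corank one. Choose $\lambda$ with $s(\varphi_\lambda)s^*(\varphi_\lambda)\ne0$ at each of these finitely many points. Then $T^{Q\cup\lambda}_S(x)$ is linear in $\rho_\lambda$ with coprime coefficients, so it is irreducible.
\end{proof}

\subsection{Comparing Selmer groups}
If $L'\subset L_\infty$ is finite over $L$, the primes above $Q$ are ultraprimes for $\Gal(L_\infty/L')$. We write $T^Q_{L'}(\chi;\rho)$ for the value obtained by placing $\rho_\ell$ at every prime above $\ell$.

\begin{lemma}\label{l:factorT}
Let $L'/L$ be cyclic, let $\eta$ run over its characters, and let $\chi$ be a character of $G$ of finite order. Suppose that $(\chi|_{L'},S[\chi|_{L'}])$ and all $(\chi\eta,S[\chi\eta])$ are regular. If $Q$ is as in Proposition \ref{p:generic}(ii) for the $\chi\eta$, then
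\[T^Q_{L',S[\chi|_{L'}]}(\chi;\rho)\propto\prod_\eta T^Q_{S[\chi\eta]}(\chi\eta;\rho).\]
\end{lemma}
\begin{proof}
Restriction and twisted corestriction respect the local conditions after multiplication by a fixed non-zero integer. Indeed, where $\chi\eta$ is ramified, its unramified local classes are killed by such an integer. So, inside $\Hom(\GG,\overline\QQ_p)$, the kernel for $L'$ is the sum of the kernels for the $\chi\eta$. Thus both sides have the same zeros. They have the same degree, and the right side is square-free.
\end{proof}

For $v_0\notin\Sigma_p$ put $\mathcal S=Q\cup v_0$. The group of $\mathcal S$-units has rank $g+r$. Let $h_{\mathcal S}$ be the $\mathcal S$-class number, and define
\[\mathcal R^Q(\rho)=\lim_n\frac{h_{\mathcal S}\,[\oo_\Sigma^\times:U_1]}{|\mu_L|}\det\bigl(\log_\Sigma,(\rho_\ell)_{\ell\in Q}\bigr).\]
The determinant uses a basis of the $\mathcal S$-units modulo torsion and a $\ZZ_p$-basis of $\log U_1\subset L_\Sigma$.

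\begin{prop}\label{p:cnT}
We have $T^Q_{\{v_0\}}(1)\doteq\mathcal R^Q$.
\end{prop}
\begin{proof}
Let each $\rho_\ell$ be a primitive vector over $\oo$. By class field theory, the cokernel of the transpose of $M(\rho)$ is, in the limit, an extension of $\mathrm{Cl}_{\mathcal S}\otimes\oo$ by the cokernel of
\[\oo_{L,\mathcal S}^\times\otimes\oo\longrightarrow(\oo_\Sigma^\times\widehat\otimes\oo)\oplus\oo^Q.\]
Since $\mu_L$ injects into $\oo_\Sigma^\times$, its length is the valuation of $\mathcal R^Q(\rho)$, possibly infinite. This holds for every $\oo$. So the two multilinear forms have the same zeros and are proportional, with a unit as ratio.
\end{proof}

\section{Eisenstein classes and a refined class number formula}\label{s:eis}

\subsection{The Eisenstein class}
The abelian variety $\CC^\Sigma/\oo_F$ has potentially good ordinary reduction. The action of $\oo_F\otimes\ZZ_p$ splits its connected--\'etale sequence. So it is a canonical lift, with a model $A_F$ over $W$. Put $A=\oo_L\otimes_{\oo_F}A_F$.

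The formal group of $A$ is $\mathrm{Spf}\,W[[X]]$, where $X\subset L_\Sigma$ is the inverse different. An element $y\in X$ gives the character $q^y$ with $q^y(z)=\mathbf e(\mathrm{Tr}\,yz)$ on $L_\Sigma/\oo_\Sigma$. The module of top differentials is $\MM=W[[X]]\omega_0$, where $\omega_0=\bigwedge d\log q^{y_i}$ for a basis $(y_i)$ of $X$.

Fix a prime $\fc\nmid p|\mu_L|$ and a section $P\ne0$ of $A[\fc]$. Let $\mathcal I$ be the group of fractional ideals prime to $\Sigma_p$ and $\fc$. Let $\bA$ be the ring of finite ad\`eles away from these primes. Let $\Pi\subset L^\times$ be the torsion-free group of elements that are units at $\Sigma_p$ and congruent to $1$ modulo $\fc$.

The schemes $A_\fa=\fa\otimes A$, for $\fa\in\mathcal I$, form an inverse system under \'etale isogenies. The group $\Pi$ acts on this system and fixes $0$ and $P$. The torsion sections of $A_\fa$ of order prime to $\Sigma_p$ and $\fc$ form the group $\bA/\widehat\fa$.

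Let $\delta_0\in H^g_0(\MM)$ be the class of the zero section in local cohomology. The composite $W[-g]\to R\Gamma_0(\MM)\to\MM$ defines $\epsilon\in H^g(\oo_\Sigma^\times,\MM)$. Here and below, group cohomology is that of abstract groups. Write $\Dist(Z,\MM)=\Hom(C_c^\infty(Z,\ZZ),\MM)$, and consider
\begin{equation}\label{eq:dist}
0\to\MM\to\Dist(\bA,\MM)\to\Dist(\bA\setminus0,\MM)\to0.
\end{equation}

Let $\mathcal K$ and $\mathcal K^\circ$ be the derived inverse limits, under trace maps, of $R\Gamma(A_\fa,\Omega^g)$ and $R\Gamma(A_\fa\setminus\{0,P\},\Omega^g)$. Godement resolutions on the \'etale site make these complexes of $\Pi$-modules.

The isogeny attached to the $\Sigma_p^c$-part of $p$ lifts a Verschiebung, so its dual is zero on Lie algebras modulo $p$. By Serre duality, its trace on $H^i(\Omega^g)$ is divisible by $p$ for $i<g$. Hence $\mathcal K\cong W[-g]$. The localization triangle now gives a unique class in $H^{g-1}(\Pi,\mathcal K^\circ)$ with residue $\delta_0-\delta_P$. Restricting it to the completions along the non-zero sections in $\bA/\widehat\fa$ gives
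\[E\in H^{g-1}\bigl(\Pi,\Dist(\bA\setminus0,\MM)\bigr).\]
Restriction to the completions maps the localization triangle to \eqref{eq:dist}, and $P$ meets none of these completions. Therefore
\begin{equation}\label{eq:dE}
\text{the boundary of $E$ in }H^g(\Pi,\MM)\text{ is }\pm\epsilon.
\end{equation}

Let $X^\times$ be the set of $\oo_\Sigma$-generators of $X$, and put $d_\Sigma=[X:\oo_\Sigma]$. We view $\mu\in W[[X]]$ as a measure, and pair $\mu\omega_0$ with a function $f$ on $X^\times$ by
\[d_\Sigma^{-1}\int_{X^\times}f(y)\Nm(y)^{-1}d\mu.\]
This pairing is integral. It is equivariant when $\gamma$ acts on $X^\times$ by $\gamma^{-1}$. Let $\bar\epsilon\in H^g(\oo_\Sigma^\times,W)$ be the pairing of $\epsilon$ with $f=1$.

\begin{lemma}\label{l:local}
There is $u\in W^\times$ such that, modulo every power of $p$, the restriction of $\bar\epsilon$ to $U_1\cong\ZZ_p^g$ is $u[\oo_\Sigma^\times:U_1]$ times the volume class.
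\end{lemma}
\begin{proof}
The cohomology of $\ZZ_p^g$ modulo $p^k$ is an exterior algebra, and agrees with that of $\ZZ^g$. The $U_1$-orbits in $X^\times$ are permuted by $\oo_\Sigma^\times$, so they contribute equally. It suffices to show that one orbit $y_0+X_1$, where $X_1=p^3X$, contributes a non-zero class modulo $p$. On this orbit $d_\Sigma\Nm(y)$ is a constant unit modulo $p$.

Put $U_0=1+p^2\oo_\Sigma$. Let $H=X_1\rtimes U_0$ be the group of maps $y\mapsto y_0+\gamma(y-y_0)+z$. It acts on $\MM/p$, with translations acting by multiplication by $q^z$, and it fixes $\delta_0$. So $\epsilon$ extends to $H$. Taking the mass of $y_0+X_1$ gives $\epsilon'\in H^g(H,\overline{\mathbb F}_p)$.

Restrict first to the lattice spanned by a basis $(z_i)$ of $X_1$. Its cohomology is computed by the Koszul complex of the $q^{z_i}-1$, which is exact away from the origin. Hence
\[H^0\bigl(\ZZ^g,H_0^g(\MM/p)\bigr)\cong H^g(\ZZ^g,\MM/p)=\overline{\mathbb F}_p[X/X_1].\]
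The image of $\delta_0$ is non-zero and $X$-invariant, so every coset has non-zero mass. Thus $\epsilon'|_{X_1}\ne0$.

By the Leray--Hirsch theorem, $\epsilon'$ is a non-zero multiple of the volume class of the quotient $X_1/pX_1$ of $H$, modulo the ideal generated by $H^1(U_0,\overline{\mathbb F}_p)$. The linear action of $U_1$ embeds it in $H$ by $\gamma\mapsto((\gamma-1)y_0,\gamma)$. That ideal vanishes on $U_1=U_0^p$, and $U_1/U_1^p$ maps isomorphically to $X_1/pX_1$. So $\epsilon'|_{U_1}\ne0$.
\end{proof}

\subsection{The $p$-adic $L$-function and its derivatives}
Let $x$ be a character of $\mathcal G_S$ with values in a discrete $W$-algebra $R$. Let $Q$ be a set of $r$ primes as in \S\ref{ss:sel}, and assume $\fc\notin S\cup Q$.

Let $\mathcal I^Q\subset\mathcal I$ be the group of ideals prime to $Q$. The group $\Pi$ acts on it with finitely many orbits, and the stabilizer $\Pi_Q$ is free of rank $g-1+r$. The sum of the orientation classes of the orbits is a class
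\[\vartheta_Q\in H_{g-1+r}(\Pi,\ZZ[\mathcal I^Q]),\]
invariant under translation by $\mathcal I^Q$.

For a function $f$ on $L_v^\times$, let $df$ be the cocycle $\gamma\mapsto\gamma f-f$. The cocycle $z_v=d1_{\oo_v}$ has values in $C_c(L_v^\times/\oo_v^\times,\ZZ)$. We fix an orientation of $\oo_L^\times\otimes\QQ$, and orient the $\Pi_Q$ so that $\vartheta_{Q\cup v}\cap z_v=\vartheta_Q$. For $\rho_v\in\Hom(L_v^\times,R)$, the cocycle $z(\rho_v)=d(\rho_v1_{\oo_v})$ has values in $C_c^\infty(L_v,R)$. Its value at $0$ is $-\rho_v$.

For $\fa=(a_v)\in\mathcal I^Q$ define a function of $y\in X^\times$ and of the coordinates $b_v$ of $\bA$ outside $Q$:
\[\Phi(\fa)=x_\Sigma(y)\prod_{v\in S}x_v(b_v)^{-1}1_{a_v\oo_v^\times}(b_v)\prod_{v\notin S\cup Q}x_v(a_v)^{-1}1_{a_v\oo_v}(b_v).\]
The map $\Phi$ is $\Pi$-equivariant. Since $S\ne\emptyset$, all supports avoid $0\in\bA$, and we may put
\[Z_S^{Q,\fc}(x;\rho)=\Bigl\langle E,\ \Phi_*\vartheta_Q\cap\bigcup_{v\in Q}z(\rho_v)\Bigr\rangle,\qquad\zeta_S^\fc=Z_S^{\emptyset,\fc}.\]
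Taking the limit over $R$ gives $\zeta_S^\fc\in W[[\mathcal G_S]]$.

\begin{lemma}\label{l:Z}
The forms $Z^{Q,\fc}_S$ satisfy the last two relations of \eqref{eq:T}, with equality. In the notation \eqref{eq:Psi},
\[\zeta^\fc_{S\cup Q}(x\Psi)\equiv(-1)^rZ_S^{Q,\fc}(x;\rho)\pmod{(Y)^{r+1}}.\]
\end{lemma}
\begin{proof}
The cocycle $z(\ord_v)$ is a translate of the image of $z_v$ under $1_{a\oo_v^\times}\mapsto1_{a\oo_v}$. This gives the relation for $\ord_v$. The identity $1_{\oo_v^\times}=1_{\oo_v}-1_{\varpi_v\oo_v}$ and the translation invariance of $\vartheta_Q$ give the Euler factor.

For the congruence, write $\vartheta_\emptyset=\vartheta_Q\cap\bigcup z_v$. The local cocycle at $v\in Q$ becomes $d(\Psi_v^{-1}1_{\oo_v})$, for the action twisted by $\Psi_v^{-1}$. As $1_{\oo_v}\in C_c^\infty(L_v)$, we may replace it by $d((\Psi_v^{-1}-1)1_{\oo_v})$. This is congruent to $-z(\rho_v)$ modulo $(Y)^2$.
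\end{proof}

The next computation is a special case of the one in \cite{KS}. We include it because we need the exact constant, and sets $S$ that do not contain $\Sigma_p^c$.

\begin{prop}\label{p:int}
Let $x$ be a character of $\mathcal G_S$ that is the avatar of a Hecke character $\chi$ of type $(k,0)$, with $k\ge4$. Then $\zeta_S^\fc(x)$ is $\NN\fc-x(\fc)^{-1}$ times the right side of \eqref{eq:int}. The unit $C_L$ depends only on $L$, and $\Omega_{1,L}=\Omega_{1,F}^{[L:F]}$.
\end{prop}
\begin{proof}
Let $z_\sigma$ be the coordinates on $A(\CC)=\CC^\Sigma/\oo_L$. Then $d\log q^y=\sum_\sigma c_\sigma\sigma(y)dz_\sigma$, where $c_\sigma\ne0$ depends only on $\sigma|_F$. Put $c_L=\prod c_\sigma$ and $D=\prod\partial/\partial z_\sigma$. The operator $D$ multiplies measures by $c_L\Nm(y)$. Also $\omega_0=\det(\sigma y_i)c_L\,dz$, with $\det(\sigma y_i)\doteq d_\Sigma^{-1/2}$.

On $X$ write $\chi_\Sigma1_{X^\times}(y)=\sum_{z\in L_\Sigma/\oo_\Sigma}\phi(z)\mathbf e(\mathrm{Tr}\,yz)$. Up to a fixed unit, the pairing of $f\,dz\in\MM$ with $x_\Sigma=\chi_\Sigma\Nm^k$ is
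\begin{equation}\label{eq:moment}
d_\Sigma^{-1/2}c_L^{-k}\sum_z\phi(z)(D^{k-1}f)(z).
\end{equation}
By Shapiro's lemma, $\zeta^\fc_S(x)$ involves only the unit group $\Pi_\emptyset$ and one sufficiently small level $\mathfrak b\in\mathcal I$. So we must evaluate $D^{k-1}$ of our equivariant class on $A_{\mathfrak b}(\CC)\setminus\{0,P\}$ at torsion points.

The group $\Pi_\emptyset$ acts freely and cocompactly on $\mathcal H=\mathbb R_{>0}^g/\mathbb R_{>0}$. For $h\in\mathcal H$ put $s_i=h_i\bar z_i$ and
\[\eta=(g-1)!\,\Bigl(\sum s_iz_i\Bigr)^{-g}\sum_i(-1)^{i-1}s_i\bigwedge_{j\ne i}ds_j,\qquad d=\bar\partial_z+d_h.\]
The form $\eta\,dz$ is closed and invariant. For fixed $h$ it is the Bochner--Martinelli form, with residue $\pm\delta_0$. For $k\ge3$ the series
\[\sum_{\lambda\in\mathfrak b}\bigl(D^{k-1}\eta(z+\lambda)-D^{k-1}\eta(z-P+\lambda)\bigr)\]
converges. Up to sign, it has the same residues as $D^{k-1}$ of our class.

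The difference comes from the equivariant cohomology of $A_{\mathfrak b}(\CC)$ in degree $g-1$. By the unit theorem, the characters of $\Pi_\emptyset$ on $H^i(A_{\mathfrak b},\oo)$ have infinite order for $0<i<g$, whereas $\Nm$ has finite order. So the difference comes from constant functions, and $D$ kills it. The two classes therefore agree for $k\ge4$.

The substitution $t_i=s_iz_i/\sum s_jz_j$ and Dirichlet's integral give
\[\int_{\mathcal H}D^{k-1}\eta(\lambda)=\pm(-1)^{gk}(k-1)!^{\,g}\Nm(\lambda)^{-k}.\]
Unfolding gives a sum over $(\mathcal I\times L^\times)/\Pi$. Since $\Nm(\lambda)^{-k}=\prod_{v\nmid\infty}\chi_v(\lambda)$, this sum is an Euler product. Its factor is $1$ at $v\in S$, and $L_v(0,\chi)$ at $v\notin S\cup\Sigma_p\cup\fc$. At $\fc$ it is
\[(\NN\fc-1)L_\fc(0,\chi)-\chi(\fc)^{-1}=(\NN\fc-\chi(\fc)^{-1})L_\fc(0,\chi).\]
At $\Sigma_p$ it is $\int\phi\chi_\Sigma\,d^\times z$, with $\oo_\Sigma^\times$ of volume one. Tate's local functional equation evaluates this as $d_\Sigma^{1/2}\prod_\fp\gamma(0,\chi_\fp)^{-1}$. Now \eqref{eq:moment} gives the result, with $\Omega_1=(-1)^gc_L^{-1}$.
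\end{proof}

These characters are Zariski dense. So $\zeta_S=\zeta_S^\fc/(\NN\fc-\fc^{-1})$ is independent of $\fc$, and it is defined at every character other than $\cyc$. Let $G$ be an admissible quotient of $\mathcal G_S$. The elements $\NN\fc-\fc^{-1}$ generate an ideal of height at least two in the Cohen--Macaulay ring $W[[G]]$. Hence $\zeta_S\in W[[G]]$. It is not a zero divisor, since convergent Euler products do not vanish.

For $S\supset\Sigma_p^c$, \cite[Theorem 5.24]{KS} gives a measure whose values at all types $(\alpha,\beta)$ with $\alpha\ge1$, $\beta\ge0$ have the form \eqref{eq:int}, up to a non-zero constant and translation by a group element. For CM fields this goes back to \cite{Ka,HT93}. The factor $\gamma^{-1}$ is written there in terms of Gauss sums and Euler factors. Comparison with Proposition \ref{p:int} shows that our $\zeta_S$ satisfies \eqref{eq:int} in general.

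\subsection{The class number formula}
Let $\mathbf W$ be the inverse limit of the ultrapowers of the rings $W/p^k$. It is a complete discrete valuation ring, faithfully flat over $W$. For a set $Q$ of ultraprimes for $G$, the limit of the forms $Z_S^{Q,\fc}$ has coefficients in the completed group ring over $\mathbf W$ of the largest common quotient of $G$ and $\mathcal G_S$. Put $Z_S^Q=Z_S^{Q,\fc}/(\NN\fc-\fc^{-1})$.

\begin{thm}\label{t:cn}
For every $v_0\notin\Sigma_p$ we have $Z^Q_{\{v_0\}}(1)\doteq\mathcal R^Q\doteq T^Q_{\{v_0\}}(1)$.
\end{thm}
\begin{proof}
Put $\mathcal S=Q\cup v_0$, so that $\vartheta_Q=\vartheta_{\mathcal S}\cap d1_{\oo_{v_0}}$. Consider
\[0\to C_c^\infty(\bA\setminus0)\to C_c^\infty(\bA)\to\ZZ\to0.\]
The cycle defining $Z^{Q,\fc}_{\{v_0\}}(1;\rho)$ is, up to sign, the boundary of the chain obtained by replacing $d1_{\oo_{v_0}}$ with $1_{\oo_{v_0}}$. The value of this chain at $0\in\bA$ is $\pm|\mathcal I^{\mathcal S}/\Pi|\cdot[\Pi_{\mathcal S}]\cap\bigcup\rho_\ell$. By \eqref{eq:dE},
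\[Z^{Q,\fc}_{\{v_0\}}(1;\rho)=\pm|\mathcal I^{\mathcal S}/\Pi|\,\Bigl\langle\bar\epsilon\cup\bigcup\rho_\ell,\ [\Pi_{\mathcal S}]\Bigr\rangle.\]
Lemma \ref{l:local} determines $\bar\epsilon$ up to torsion of bounded exponent, which disappears in the limit. So the pairing is a unit times $[\oo_\Sigma^\times:U_1]\det(\log_\Sigma,\rho)$, computed on a basis of $\Pi_{\mathcal S}$.

Let $i=[\oo_{L,\mathcal S}^\times:\Pi_{\mathcal S}]$. This determinant is $i/|\mu_L|$ times the one in $\mathcal R^Q$, and $|\mathcal I^{\mathcal S}/\Pi|=h_{\mathcal S}(\NN\fc-1)/i$. This proves the first equality. The second is Proposition \ref{p:cnT}.
\end{proof}

\begin{prop}\label{p:artin}
Suppose $\sum_in_i\Ind_{L_i}^L\chi_i=0$, where the $\chi_i$ have finite order.
\begin{enumerate}
\item[(i)] As a function of $x$ on $\mathcal G_S$, the product $\prod_i\zeta_{L_i,S[\chi_i]}(\chi_ix)^{n_i}$ is a constant unit $C$, independent of $S$.
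\item[(ii)] Suppose the $L_i$ and the fields cut out by the $\chi_i$ lie in $L_\infty$. Then, after clearing denominators, $\prod_iZ^Q_{L_i,S[\chi_i]}(\chi_i;\rho)^{n_i}=C$.
\end{enumerate}
In particular $Z_S^Q$ is independent of $\fc$.
\end{prop}
\begin{proof}
Part (i) follows from Proposition \ref{p:int}. The $L$-functions are inductive, and the $\gamma$-factors are inductive up to fourth roots of unity that depend only on the fields.

For (ii), it suffices to treat $\rho_\ell$ with coefficients in $\ZZ_p$. Choose $\gamma\in G$ fixing all the finite extensions involved, with $\cyc(\gamma)=1$ and $\xi(\gamma)\ne1$. Lemma \ref{l:GW} gives $q$ and global homomorphisms $\tilde\rho$ whose components at $Q$ are a fixed multiple of $\rho$.

For $j\in\ZZ$, apply (i) to $S\cup Q\cup q$ and $x=(1+Y)^{\tilde\rho+j\log\xi}$. By Lemma \ref{l:Z}, the lowest coefficients give the desired identity for $Q\cup q$, evaluated at the components of $\tilde\rho+j\log\xi$. In the limit only the component at $q$ depends on $j$. It does so through $j$ times a non-zero multiple of $\ord_q$. The coefficient of the highest power of $j$ is therefore the identity for $Q$.

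For the last assertion, use the relation $\chi-\chi=0$ with two choices of $\fc$.
\end{proof}

\section{The main conjecture}

\subsection{Characters of finite order}

\begin{prop}\label{p:finite}
There is $a_L\in\widehat\ZZ^\times$ with the following property. If $\chi\ne1$ has finite order and $(\chi,S)$ is regular, there is a constant $u(\chi)\ne0$ such that
\[Z_S^Q(\chi)=u(\chi)\,T_S^Q(\chi^{a_L})\]
for every finite set $Q$ of ultraprimes for any admissible group through which $\chi$ factors. If $L'/L$ is solvable, then $a_{L'}=a_L$.
\end{prop}
\begin{proof}
For $\chi\ne1$, changing the regular set $S$ multiplies the forms by non-zero constants independent of $Q$. So we omit $S$. An ultraprime for a group is one for each admissible quotient, so we may work with groups of rank two.

\emph{Step 1.} Let $L'=L_\chi$, and let $v_0$ be inert in $L'$. Take $Q\ne\emptyset$ as in Proposition \ref{p:generic}(ii) for the characters $\eta\in\langle\chi\rangle$ and the sets $\{v_0\}[\eta]$. Proposition \ref{p:artin}, Theorem \ref{t:cn} over $L'$ and Lemma \ref{l:factorT} give
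\[\prod_\eta Z^Q(\eta)\propto Z^Q_{L'}(1)\propto T^Q_{L'}(1)\propto\prod_\eta T^Q(\eta).\]
All the factors of the two products are multilinear. By unique factorization, there is a unique permutation $\pi$ of $\langle\chi\rangle$ with $Z^Q(\eta)\propto T^Q(\pi\eta)$.

Substituting $\ord$ shows that $\pi$ and the constants are unchanged when $Q$ is enlarged. Since any $Q$ has a suitable enlargement, they serve for all $Q$. We have $\pi(1)=1$ by Theorem \ref{t:cn}. By uniqueness, $\pi$ restricts to the permutation attached to any subgroup. Thus we obtain a map $\pi_L$ on all characters of finite order, and $\pi_L(\chi)$ generates $\langle\chi\rangle$.

\emph{Step 2.} Let $\chi\notin\langle\eta\rangle$ and $L'=L_\eta$. Write $\pi_{L'}(\chi|_{L'})=\chi^{a}|_{L'}$ with $a\in\widehat\ZZ^\times$. Take $S=\{v\}$ with $\eta(v)=1\ne\chi(v)$. For suitable $Q$,
\[\prod_jT^Q\bigl(\pi_L(\chi\eta^j)\bigr)\propto\prod_jZ^Q(\chi\eta^j)\propto Z^Q_{L'}(\chi)\propto T^Q_{L'}(\chi^a)\propto\prod_jT^Q(\chi^a\eta^j).\]
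Therefore
\begin{equation}\label{eq:coset}
\pi_L(\chi\eta)\in\pi_L(\chi)\langle\eta\rangle,\qquad\pi_L(\chi)|_{L'}=\pi_{L'}(\chi|_{L'}).
\end{equation}

\emph{Step 3.} Let $\chi,\chi'\ne1$ be killed by $m$. Choose $\eta$ of order $m$ with $\langle\eta\rangle\cap\langle\chi,\chi'\rangle=1$, and write $\pi_L(\chi\eta)=(\chi\eta)^a$. Apply the first relation of \eqref{eq:coset} twice, exchanging $\chi$ and $\eta$. It gives $\pi_L(\chi)=\chi^a$ and $\pi_L(\eta)=\eta^a$. So $a$ is determined modulo $m$ by $\eta$, and the same $a$ serves for $\chi'$. Hence $\pi_L$ is a power map $\chi\mapsto\chi^{a_L}$.

The second relation of \eqref{eq:coset} gives $a_{L'}=a_L$ for cyclic extensions, and so for solvable ones.
\end{proof}

\subsection{Iwasawa theory}

\begin{thm}\label{t:weak}
For $G$ and $S$ as in Theorem A, we have $\zeta_S\doteq[a_L]\tau_S$ in $W[[G]]$.
\end{thm}
\begin{proof}
Write $a=a_L$. The characters $\chi$ of finite order with $(\chi,S)$ regular are Zariski dense. Proposition \ref{p:finite} therefore gives, for all $Q$,
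\begin{equation}\label{eq:cross}
\zeta_S\cdot[a]T_S^Q=Z_S^Q\cdot[a]\tau_S.
\end{equation}
The coefficients of $Z_S^Q$ lie in $\mathbf W[[G]]$, by the argument used for $\zeta_S$.

Let $\mathfrak P$ be a height one prime of $\ZZ_p[[G]]$, and let $x$ be the tautological character modulo $\mathfrak P$. The regularity conditions for $x^a$ hold at the primes above $p$, since their decomposition groups have rank at least two.

If $p\in\mathfrak P$, they hold at all primes of $S$, since all decomposition groups are infinite. If $p\notin\mathfrak P$, we work on the unique irreducible component through $\mathfrak P$, and remove from $S$ the primes that are unramified on this component. This removes the factors $1-v$ and $[a](1-v)$ from the analytic and algebraic terms, and these factors are non-zero and associate. The resulting pair is regular.

In both cases, Proposition \ref{p:generic}(i) gives a $Q$ for which some coefficient of $[a]T^Q_S$ is a unit at $\mathfrak P$. By \eqref{eq:cross}, $[a]\tau_S$ divides $\zeta_S$ at every height one prime of $\mathbf W[[G]]$. In particular $\tau_S$ is not a zero divisor. This ring is Cohen--Macaulay and faithfully flat over $W[[G]]$. So $\zeta_S=u_L\cdot[a]\tau_S$ with $u_L\in W[[G]]$, and then $Z_S^Q=u_L\cdot[a]T_S^Q$.

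We next show that $u_L(1)$ is a unit. For this we may replace $G$ by an admissible quotient of rank two. Fix $v_0\in S$, and choose $Q$ with $T^Q_{\{v_0\}}(1)\ne0$. Project the last identity to the group ring of $\xi(G)$, cancel the Euler factors at $S\setminus v_0$, and evaluate at $1$. We get $Z^Q_{\{v_0\}}(1)\doteq u_L(1)T^Q_{\{v_0\}}(1)$. So $u_L(1)$ is a unit by Theorem \ref{t:cn}.

Finally, let $\eta$ be a character of $G$ of order prime to $p$. Lemma \ref{l:artintau} and Proposition \ref{p:artin}(i) give $\prod_ju_L(\eta^j)\doteq u_{L_\eta}(1)$. So every $u_L(\eta)$ is a unit, and hence so is $u_L$.
\end{proof}

\begin{cor}\label{c:b}
Let $L'/F$ be Galois and put $b=a_{L'}$. Then $\zeta_S\doteq[b]\tau_S$ over every intermediate field $L$, for all $G$ and $S$ as in Theorem A.
\end{cor}
\begin{proof}
By Solomon's induction theorem, the trivial character of $\Gal(L'/L)$ is an integral combination of characters $\Ind_H1$ with $H$ solvable. The fixed field of each $H$ has constant $b$, by Proposition \ref{p:finite}. Apply Theorem \ref{t:weak} to these fields, and then Lemma \ref{l:artintau} and Proposition \ref{p:artin}(i). This proves the claim when $S\cup\Sigma_p$ contains the primes ramified in $L'/L$. Cancelling Euler factors gives the general case.
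\end{proof}

It remains to prove that $b=1$, and we may now take $L=F$.

\subsection{Congruences with CM forms}
This subsection adapts the method of \cite{HT93,HT94}. Fix $m>1$ prime to $p$. Choose a Hecke character of $F$ of some type $(\alpha,0)$, with avatar $x$ and conductor $\mathfrak f$, as follows.
\begin{enumerate}
\item[(a)] The ideal $\mathfrak f$ is prime to $\mathfrak f^c$. Its prime divisors are the primes of $\Sigma_p$ and two primes $\mathfrak r,\mathfrak r'\nmid p$.
\item[(b)] On inertia at $\mathfrak r$ the character $x$ has order $m$. On inertia at $\mathfrak r'$ it has odd prime order $m'\ne p$.
\item[(c)] The character $x/x^c$ is residually non-trivial on each decomposition group above $p$.
\end{enumerate}
To construct it, multiply $\xi$ by a sufficiently ramified character of finite order of $\xi(G_F)$, and by characters of conductors $\mathfrak r$ and $\mathfrak r'$. Take $\mathfrak r$ split in $F(\mu_m,(\oo_F^\times)^{1/m})$. Take $m'$ large, and prescribe the $m'$-th power residue symbols of the $p$-units at $\mathfrak r'$ so that (c) holds.

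Multiplying by powers of $\xi$ gives characters $\chi_k$ of type $(k-1,0)$ and conductor $\mathfrak f$, for $k\ge12$ in an arithmetic progression. Their avatars are specializations of one character $x$ with values in a ring $R_0\cong\oo[[T]]$. Put
\[w=x/x^c,\qquad y=w\cyc.\]
At weight $k$, the character $y$ has type $(k,k-2)$. Let $S$ consist of $\Sigma_p^c$, the primes $\mathfrak r,\mathfrak r'$ and their conjugates, and the primes ramified in $F/K$. A subscript $W$ denotes completed extension of scalars to the compositum $\oo W$.

\begin{prop}\label{p:HT}
There is a non-zero $f\in R_{0,W}$ with the following property. Let $\mathcal T$ be a finite set of primes of $F$, prime to $p\mathfrak f\mathfrak f^c$ and to the discriminant, with $\mathcal T\cap\mathcal T^c=\emptyset$. Let $\Psi:G_F\to\Delta$ be a homomorphism to a finite abelian $p$-group, unramified outside $\mathcal T$. Put $S'=S\cup\mathcal T\cup\mathcal T^c$, and let $\sigma_v$ generate tame inertia at $v$. Then in $R_{0,W}[\Delta]$ the element $\zeta_{S'}(y\Psi/\Psi^c)$ divides
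\[f\cdot\prod_{v\in\mathcal T}(\Psi(\sigma_v)-1)^3\cdot\zeta_{S'}(x\Psi)\,\zeta_{S'}(x\Psi\cyc^{-3})\cdot\tau_{S'}(y\Psi/\Psi^c).\]
\end{prop}
\begin{proof}
Let $\psi$ run over the characters of $\Delta$ that are ramified at every prime of $\mathcal T$. Let $R$ be the image of $R_0[\Delta]$ under the product of these characters. The kernel of $R_0[\Delta]\to R$ is killed by $\prod(\Psi(\sigma_v)-1)$. So it suffices to prove the divisibility in $R_W$, with exponent $2$ in place of $3$.

\emph{Step 1: a Rankin--Selberg quotient.} Put $\chi=\chi_k\psi$. The theta series $\theta$ with coefficients $\chi(\fa)^{-1}$ is an ordinary Hilbert newform over $K$ of parallel weight $k$. By (a), its level $\fn$ equals the conductor of its nebentypus $\nu$. So all cusp forms of this level and character are new.

Let $E_4$ be the Eisenstein series of weight $4$ and level one. Let $E'$ be the Eisenstein series of weight $k-4$ with coefficients $\sum_{\mathfrak d\mid\mathfrak m}\nu(\mathfrak d)\NN\mathfrak d^{k-5}$. Its constant term is $2^{-[K:\QQ]}L(5-k,\nu)$ at the cusps above $\infty$, and zero at the others. Let $\lambda$ be the coefficient of $\theta$ in $E_4E'$.

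Write $D(s,\cdot,\cdot)$ for the Dirichlet series formed from products of Fourier coefficients. Unfolding \cite[\S4]{Sh} gives
\[\lambda=c_1(k)\,\frac{L(5-k,\nu)\,D(k-1,\bar\theta,E_4)}{\NN\fn\prod_{v\mid\fn}(1+\NN v^{-1})\cdot\mathrm{Res}_{s=k}D(s,\bar\theta,\theta)}.\]
Here and below, the $c_i(k)$ are non-zero and independent of $\mathcal T$ and $\psi$, and we suppress values of $\psi$ at fixed id\`eles. At $v\mid\fn$ the last series has Euler factor $(1-\NN v^{k-1-s})^{-1}$. Comparing Euler products gives
\[\lambda=c_2(k)\,\frac{L(5-k,\nu)}{\NN\fn\,L(k-4,\nu^{-1})}\cdot\frac{L(0,\chi)L(-3,\chi)}{L(1,\chi/\chi^c)}.\]
Apply the functional equation to the first quotient. Since $\psi$ is unramified at $p$, the dependence on $\mathcal T$ and $\psi$ is through character values, powers of $\NN v$ and Gauss sums at $v\in\mathcal T$. These are interpolated by units of $R_W$. By \eqref{eq:int}, at all the points $(k,\psi)$ we have
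\begin{equation}\label{eq:RS}
\lambda\cdot\mathcal E\cdot\zeta_{S'}(y\Psi/\Psi^c)=c_3(k)\cdot u\cdot\zeta_{S'}(x\Psi)\zeta_{S'}(x\Psi\cyc^{-3}).
\end{equation}
Here $u\in R_W^\times$, and $\mathcal E\in R$ is the product of the inverse Euler factors at $S'$ of the two characters on the right. The inverse Euler factors on the left are the constants $1-\NN v^{-1}$ at the primes ramified in $F/K$; they are absorbed in $c_3$.

\emph{Step 2: the Hecke algebra.} Consider the ordinary eigenforms of these weights, levels and characters that are congruent to $\theta$, including their eigenvalues at $p$. Let $\TT$ be the $R$-algebra generated by the operators $T_{\mathfrak l}$, $\mathfrak l\nmid\fn$, acting on them. It is local, reduced, and finite and torsion-free over $R_0$ \cite{Hi88,Wi}. The theta series give $\theta:\TT\to R$. Let $I$ be its kernel.

The forms $E'$ have $R$-adic Fourier expansions. For the constant term this follows from \cite{DR}, since the character is residually ramified below $\mathfrak r$. So $E_4E'$ is $R$-adic after multiplication by a fixed integer $c_0\neq0$. Apply the ordinary projector, the idempotent of our maximal ideal, and an element $t\in\Ann_\TT(I)$. By strong multiplicity one, the result is $c_0\theta(t)\lambda\cdot\theta$. Hence $c_0\theta(t)\lambda\in R$.

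For $\Delta=1$ and $\mathcal T=\emptyset$, there is such a $t$ with $\theta(t)\neq0$. Then \eqref{eq:RS} shows that $c_3(k)=f_1(k)/f_2(k)$ for all but finitely many $k$, with non-zero $f_i\in R_{0,W}$. For general $\Psi$ it now shows that
\begin{equation}\label{eq:cong}
c_0f_1\,\zeta_{S'}(x\Psi)\zeta_{S'}(x\Psi\cyc^{-3})\,\Fitt_R(I/I^2)\subset\zeta_{S'}(y\Psi/\Psi^c)R_W,
\end{equation}
because $\Fitt_R(I/I^2)\subset\theta(\Ann_\TT I)$.

\emph{Step 3: Galois cohomology.} Write $\tilde x=x\Psi$ and $\tilde w=\tilde x/\tilde x^c$. The representation $\Ind_F^K\tilde x$ is residually absolutely irreducible. By \cite{Wi,Tay,Ca}, it lifts to $\varrho:G_K\to\mathrm{GL}_2(\TT)$, unramified outside $\fn$, with the same determinant and with traces generating $\TT$.

At $v\mid\fn$ with $v\nmid p$, inertia acts in each classical specialization by $1\oplus\det\varrho$. At a prime of $\Sigma_p^c$, the representation $\varrho$ has a free unramified quotient of rank one lifting $\tilde x$. To see this, use (c) to diagonalize an element of the decomposition group, and then check at the classical points.

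Let $N$ be a finite $R$-module. An element of $\Hom_R(I/I^2,N)$ gives a deformation of $\Ind\tilde x$ to $R\oplus N$. On $G_F$, the diagonal part of its cocycle is $(s_0,-s_0)$ with $s_0\in\Hom(G_F,N)$. By Shapiro's lemma, the off-diagonal part is a class $s_1\in H^1(F,N(\tilde w))$. If both vanish, the traces are unchanged. So $(s_0,s_1)$ determines the element.

The homomorphism $s_0$ is unramified above $p$ and at the primes ramified in $F/K$. On the other inertia groups, the trace condition gives $(\tilde w(\sigma)-1)s_0(\sigma)=0$. So $s_0$ is unramified outside $\mathcal T\cup\mathcal T^c$, and its restrictions to inertia at $v$ and $v^c$ are killed by $\Psi(\sigma_v)-1$. Such homomorphisms are represented by an $R$-module whose Fitting ideal contains $h_F\prod(\Psi(\sigma_v)-1)^2$.

The class $s_1$ vanishes at $\Sigma_p^c$, because there the line $\tilde x^c$ deforms. So $s_1^c\in H^1(F,N(\tilde w^{-1}))$ vanishes at $\Sigma_p$. Now $\tilde w^{-1}=(y\Psi/\Psi^c)^*$. By duality and (c), such classes are represented by $H^2(C_{S'}(y\Psi/\Psi^c))$.

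All of this is functorial in $N$. So $I/I^2$ is a quotient of the sum of the two representing modules, and
\[h_F\prod_{v\in\mathcal T}(\Psi(\sigma_v)-1)^2\,\tau_{S'}(y\Psi/\Psi^c)\in\Fitt_R(I/I^2).\]
By \eqref{eq:cong}, we may take $f=c_0h_Ff_1$.
\end{proof}

\subsection{Proof of Theorem A}
Let $L'$ be the Galois closure of $L/F$, and let $b$ be as in Corollary \ref{c:b}. We work over $F$ with the family above. Specialize $x,w,y$ at one weight $k$ with $f(k)\ne0$.

By \eqref{eq:int}, $\zeta_S$ does not vanish at $x$ or $x\cyc^{-3}$, where the Euler products converge. It does not vanish at $y$, since $L(1,\chi_k/\chi_k^c)\neq0$. Hence $\tau_S(y^b)\ne0$. The pair $(y,S)$ is regular.

Let $G$ be the admissible group cut out by $\xi,\xi^c,\cyc,w$. Let $G'$ be its finite cover cut out in addition by $x$ and $x^c$. Let $\sigma\in G'$ generate inertia at $\mathfrak r'$; it has order $m'$. The element $\sigma\sigma^c$ is trivial in $G$, but $x$ and $x^c$ are non-trivial on it. We use only ultraprimes for $G$ whose Frobenius tends to $\sigma\sigma^c$ in $G'$. This condition defines a coset of a subgroup of finite index in $\GG$.

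For a set $Q$ of such ultraprimes with distinct residue characteristics, and for $z\in\{y,y^b\}$, put
\[T^-_Q(z;\rho)=T_S^{Q\cup Q^c}\bigl(z;(\rho_\ell,\rho_\ell\circ c)_{\ell\in Q}\bigr).\]
This has degree two in each $\rho_\ell$, and its value at $\rho=\ord$ is $\tau_S(z)$. We take $\log_{\ell^c}=-\log_\ell\circ c$.

\emph{Step 1: $T_Q^-(y)$ is a constant multiple of $T_Q^-(y^b)$.} For each $\ell\in Q$ choose independent vectors $\rho_{\ell,1},\rho_{\ell,2}$ in $\ZZ_p\ord\oplus\ZZ_p\log$ so that neither dual coordinate divides $T_Q^-(y^b)$.

For each $j=(\ell,i)$, Lemma \ref{l:GW} gives $q_j$ and homomorphisms $\rho^{(j)}$, with component a multiple of $\rho_{\ell,i}$ at $\ell$ and zero at the rest of $Q\cup Q^c$. We take the Frobenius of $q_j$ to tend to $\sigma(\sigma^c)^2$, on which $x$, $x^c$ and $w$ are all non-trivial.

Apply Proposition \ref{p:HT} to $\Psi=\prod(1+Y_j)^{\rho^{(j)}}$ and $\mathcal T=Q\cup\{q_j\}$, use Corollary \ref{c:b}, and pass to the limit. In a power series ring in the $Y_j$ over a discrete valuation ring, we find that $\tau_{S'}((y\Psi/\Psi^c)^b)$ divides
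\[f(k)\prod_{v\in\mathcal T}(\Psi(\sigma_v)-1)^3\,\zeta_{S'}(x\Psi)\zeta_{S'}(x\Psi\cyc^{-3})\,\tau_{S'}(y\Psi/\Psi^c).\]
The two $\zeta$-factors have non-zero constant terms, by our choice of Frobenius elements. Now take forms of lowest degree, using Lemma \ref{l:bock} and \eqref{eq:T}. Either $T_Q^-(y)=0$, or $T_Q^-(y^b)$ divides $T_Q^-(y)$ times a product of linear forms.

These linear forms are the $Y_j$ and the $\log$-coordinates of the $\rho_\ell$. None divides $T_Q^-(y^b)$: the former by choice, and the latter because $\tau_S(y^b)\ne0$. Comparing degrees proves the claim. The constant is $\tau_S(y)/\tau_S(y^b)$.

\emph{Step 2: $\tau_S(y)\ne0$.} The characters $w$ and $\cyc$ have independent logarithms. So
\[y=w\cyc,\qquad y^*=w^{-1},\qquad y^c=w^{-1}\cyc,\qquad y^{*c}=w\]
are distinct. Apply Lemma \ref{l:exp}(i), starting from the empty set. The term of degree $d$ in $T_Q^-(y;(\ord+t_\ell\log)_\ell)$ is
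\[C\det\Bigl(\sum_{\ell\in Q}t_\ell\,(s_js_k^*-s_j^cs_k^{*c})(\varphi_\ell)\Bigr)_{j,k}.\]
By Lemma \ref{l:inj}, the $4d$ homomorphisms here are linearly independent. So this term is non-zero for a suitable $Q$ with $|Q|=d$. By Step 1, $\tau_S(y)\neq0$.

\emph{Step 3: $y^b=y$.} We now know that
\[T_Q^-(y)/\tau_S(y)=T_Q^-(y^b)/\tau_S(y^b)\]
for all $Q$. Take $Q=\{\ell,\ell'\}$ with $\ell$ fixed, and compare the coefficients of $t_\ell t_{\ell'}$ in the logarithms. By Lemma \ref{l:exp}(ii), the coefficient for $y$ is
\[\sum_{\lambda\in\{\ell,\ell^c\}}\pm\,(s_\lambda s_\lambda^*-s_\lambda^cs_\lambda^{*c})(\varphi_{\ell'}).\]
The classes $s_\ell$ and $s_{\ell^c}$ are independent, as their ramification shows, and the $s_\lambda^*$ are non-zero. So this polynomial really involves homomorphisms of eigencharacter $y$.

The coefficient for $y^b$ is a polynomial in homomorphisms of eigencharacters
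\[w^b\cyc^b,\qquad w^{-b}\cyc^{1-b},\qquad w^{-b}\cyc^b,\qquad w^b\cyc^{1-b}.\]
The two coefficients agree for all $\ell'$, so $y$ is one of these four characters. Taking logarithms excludes the last three. Thus $y^b=y$.

Since $y$ has infinite order, the $p$-component of $b$ is $1$. Restricting to inertia at $\mathfrak r$ gives $b\equiv1\pmod m$. As $m$ was arbitrary, $b=1$. Theorem A now follows from Corollary \ref{c:b}. \qed

\section{Applications}

\subsection{Characteristic ideals and Artin representations}
We first deduce \eqref{eq:classical}. Let $S$ consist of $\Sigma_p^c$ and the primes not above $p$ where $\chi$ ramifies. The $\chi$-branch of $\mathfrak X_S$ differs from $X^\chi$ by the duals of $H^1$ and $H^2$ of $\Gal(L_\chi\tilde L/L)$, and of the local groups $H^0$ and $H^1_{\mathrm{ur}}$ at $S$. The local terms vanish away from $p$, because $\chi$ is ramified there and has order prime to $p$. The other terms are pseudo-null, because $\Gamma$ and its decomposition groups above $p$ have rank at least two. So $\tau_S$ generates $\chr(X^\chi)$, and \eqref{eq:classical} follows.

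For an Artin representation $V=\sum n_i\Ind_{L_i}^L\chi_i$, take $S$ large and put $\zeta_S(V\otimes x)=\prod\zeta_{L_i,S}(\chi_ix)^{n_i}$. By Proposition \ref{p:artin}, this is well defined up to a constant unit. Theorem A and Lemma \ref{l:artintau} give the following.

\begin{cor}
For every Artin representation $V$ of $G_L$, the function $\zeta_S(V\otimes x)$ lies in $\oo W[[G]]$ and generates the ideal $(\tau_S(V\otimes x))$.
\end{cor}

Hara and Ochiai \cite{HO} proved such a statement for certain $V$ that cut out CM fields, assuming the abelian main conjectures.

\subsection{Rubin--Stark elements}
\begin{proof}[Proof of Theorem B]
By \eqref{eq:classical}, only the displayed equality needs proof. It follows from the usual Euler system argument; compare \cite{BBDS,SK}.

Take $S$ as above. Let $H^i$ be the $\chi$-part of the Iwasawa cohomology of $\ZZ_p(1)$ along $L_\chi\tilde L$, with ramification restricted to $S\cup\Sigma_p$. Since $\tau_S\ne0$, Poitou--Tate duality gives a sequence
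\[0\to H^1\to\mathfrak U^\chi\to X^\chi\to H^2\to0\]
that is exact at all height one primes. Let $z$ generate $\chr(H^2)(\wedge^gH^1)^{**}$. Equivalently, $z$ is a basis of the inverse determinant of the Iwasawa cohomology complex. Write $\varepsilon^\chi=u_\chi z$. We must show that $u_\chi\in\LL^\times$.

Fix a height one prime $\mathfrak P$. The element $\varepsilon^\chi$ is Rubin's element for the auxiliary set $\{\fc\}$ divided by its Euler factor at $\fc$. Choose $\fc$ so that this factor is a unit at $\mathfrak P$.

For finite abelian $L'/L$, let $U_{L'}$ be Rubin's group of $\fc$-modified units, tensored with $\ZZ_p$. The quotients $U_{L''}/U_{L'}$ are torsion-free. So the transition maps between the modules $\Hom_{\Gal(L'/L)}(U_{L'},\ZZ_p[\Gal(L'/L)])$ are surjective. Along $L_\chi\tilde L$, the $\chi$-part of their limit maps to $\Hom_\LL(H^1,\LL)$ with cokernel an $\mathrm{Ext}^2$, which vanishes at $\mathfrak P$.

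Contracting the Rubin--Stark elements with $g-1$ compatible functionals gives an Euler system of rank one \cite[\S6]{Ru96}. By \cite[Theorem II.3.3]{Ru00}, the characteristic ideal of the dual strict Selmer group divides the value of any functional on its class in $H^1$. The hypotheses of that theorem hold because the representation has rank one and $\Gamma$ has rank at least two. This characteristic ideal is $\chr(H^2)$. So $u_\chi$ is integral at every $\mathfrak P$, and $u_\chi\in\LL$.

Choose a character $\eta$ of $\Gamma$ of finite order such that $\chi\eta$ is non-trivial on each decomposition group in $S\cup\Sigma_p$. Then $u_\chi(\eta)$ measures the failure at $p$ of the strong Stark conjecture for the corresponding character. That conjecture holds for rational characters \cite[Theorem II.6.8]{Ta}. So $\prod_\sigma u_{\chi^\sigma}(\eta^\sigma)$ is a unit, where $\sigma$ runs over $\Gal(\QQ(\chi\eta)/\QQ)$. Every factor is integral. Hence $u_\chi(\eta)$ is a unit, and so is $u_\chi$.
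\end{proof}

\subsection{Exceptional zeros}
\begin{proof}[Proof of Theorem C]
Apply Theorem A and Lemma \ref{l:bock}, with $Q=J$. They give the congruence with $T^J_{S\setminus J}(\chi;\rho)$ in place of $R_\chi(\rho)$, and with a non-zero constant independent of $\rho$.

By duality and Kummer theory, the left kernel of $M(\rho)$ over $\overline\QQ_p$ is the kernel of the map defining $R_\chi(\rho)$. This holds for all local $\rho_v$ with coefficients in $\overline\QQ_p$. So the two multilinear forms have the same zeros, and they are proportional. This proves the congruence.

Now take $\rho=\log\xi$. Its component at each $v\in J$ is a non-zero multiple of $\ord_v$. The Euler relation of Lemma \ref{l:Z} then gives $\zeta_{S\setminus J}(\chi)=uR_\chi(\ord)$.
\end{proof}

\subsection{CM abelian varieties}
\begin{proof}[Proof of Theorem D]
The representation $V_pA\otimes\overline\QQ_p$ is a sum of characters $x$. Each is the avatar of a Hecke character $\chi$ of type $(1,0)$, for a CM type $\Sigma$ lifted from a CM subfield of $L$. Moreover $L(A/L,1)=\prod L(0,\chi)$. As the reduction is potentially ordinary, $x$ has a single Hodge--Tate weight at each prime above $p$. So each $\Sigma$ is $p$-ordinary.

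At unramified primes $|\chi(v)|=\NN v^{-1/2}$, so the local factors in \eqref{eq:int} are finite and non-zero. By Theorem A, $L(0,\chi)\ne0$ if and only if $H^1(C_S(x))\otimes\QQ=0$.

For reasons of weight, the local groups $H^0$ and $H^2$ of $x$ vanish rationally. The Bloch--Kato condition is therefore all of $H^1$ at $\Sigma_p$, and zero at every other prime. So $H^1(C_S(x))\otimes\QQ=H^1_f(L,x)$. Summing over $x$, we see that $L(A/L,1)\neq0$ if and only if the $p^\infty$-Selmer group of $A$ is finite.
\end{proof}

\end{document}
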